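\documentclass[11pt]{article}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor={blue},citecolor={red}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks[3]

\begin{document}

\title{Vorticity Directions and Vortex Lines near Potential Navier-Stokes Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

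\begin{abstract}
We prove two geometric regularity criteria for local suitable weak solutions to the Navier-Stokes equations. In the first, the vorticity on each connected component of the high vorticity region lies in a cone of fixed opening angle less than $\pi$, whose axis may depend arbitrarily on the time and on the component. This extends the double cone theorem of Lei, Ren and Tian. It also shows that the Lipschitz condition of Constantin and Fefferman can be replaced by any modulus of continuity, with no Type I assumption. In the second, vorticity directions are compared only along individual vortex lines, where they are required to form uniformly acute angles. In particular, the curvature of vortex lines is unbounded near any singularity.
\end{abstract}

\section{Introduction}\label{sec:1}

We are concerned with possible singularities of the three-dimensional incompressible Navier-Stokes equations
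\begin{equation}\label{eq:NS}
\left\{\begin{array}{l}
\partial_t v-\Delta v+v\cdot\nabla v+\nabla p=0,\\
\nabla\cdot v=0.
\end{array}\right.
\end{equation}
The vorticity $\omega=\nabla\times v$ obeys
\begin{equation}\label{eq:vort}
\partial_t\omega-\Delta\omega+v\cdot\nabla\omega=\omega\cdot\nabla v,
\end{equation}
and the equations are invariant under the scaling
\[
v^{(r)}(x,t)=rv(rx,r^2t),\qquad p^{(r)}(x,t)=r^2p(rx,r^2t).
\]
There is no external force in this paper, so the blow-up with smooth forcing announced in \cite{OAI} lies outside our setting.

The energy does not control the rescaled solutions as $r\to0$. For this reason, most regularity criteria assume a scale-invariant, or \emph{Type I}, bound. Small bounds of this kind imply regularity \cite{CKN,Lin}, and so does boundedness in $L^\infty_tL^3_x$ \cite{ESS}. In general, a Type I bound only reduces the question to a Liouville problem for ancient solutions \cite{KNSS,AB}.

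A different family of criteria restricts the direction $\xi=\omega/|\omega|$ and leaves the magnitude free. Constantin and Fefferman \cite{CF} proved regularity under the condition
\begin{equation}\label{eq:mod}
|\xi(x,t)\times\xi(y,t)|\le\eta(|x-y|)\qquad\mbox{whenever }|\omega(x,t)|,\,|\omega(y,t)|>M,
\end{equation}
with $\eta(s)=Cs$. Beir\~ao da Veiga and Berselli \cite{BB} reached $\eta(s)=Cs^{1/2}$, and Berselli \cite{Be} allowed sufficiently small jumps of $\xi$. The case of H\"older exponents below $\frac12$ is posed as an open problem in \cite{BdV}. Giga and Miura \cite{GM} treated an arbitrary modulus $\eta$ for solutions obeying a pointwise Type I bound. See \cite{BP,Mi} for related criteria, and \cite{G1,G2} for recent results that assume a critical profile of the vorticity.

The work closest to ours is that of Lei, Ren and Tian \cite{LRT}, who introduced the control of vorticity fluxes into this problem. They proved that a suitable weak solution is regular if $|\xi\cdot e|\ge\delta>0$ wherever $|\omega|>M$, for one \emph{fixed} unit vector $e$. They also allowed the cone to move in time \cite[Corollary 1.6]{LRT}, but only if the directions are constrained wherever $\omega\neq0$. As they point out, that restriction prevents their result from containing those of \cite{CF,BB}.

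In this paper we remove the restriction, and we let the cone depend on space as well. Let $Q(r)=B(r)\times(-r^2,0)$. For a suitable weak solution in $Q(1)$ and $-1<t\le0$, let $\Reg(t)$ be the set of $x\in B(1)$ such that $(x,t)$ is regular, that is, $v$ is bounded in a backward parabolic cylinder with top center $(x,t)$. The high vorticity region is the open set
\[
\Omega_M(t)=\{x\in\Reg(t):|\omega(x,t)|>M\}.
\]

\begin{theorem}\label{thm:A}
Let $v$ be a suitable weak solution to the Navier-Stokes equations in $Q(1)$, and let $\delta>0$, $M\ge0$. Suppose that for almost every $t\in(-1,0)$ and every connected component $U$ of $\Omega_M(t)$, there is a unit vector $e=e(U,t)$ such that
\begin{equation}\label{eq:A}
\xi(x,t)\cdot e\ge\delta\qquad\mbox{for all }x\in U.
\end{equation}
Then every point of $B(1)\times(-1,0]$ is regular.
\end{theorem}

\begin{remark}
No continuity or measurability of $e(U,t)$ is required. If $|\xi\cdot e(t)|\ge\delta$ in $\Omega_M(t)$, then $\xi\cdot e(t)$ has a constant sign on each component. So Theorem \ref{thm:A} covers double cones with arbitrarily moving axes, and in particular \cite[Theorem 1.1]{LRT}. It also covers sets of directions that fit in no double cone. For example, the three caps of angular radius $40^\circ$ around $e_1,e_2,e_3$ are disjoint, and their union meets every great circle.
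\end{remark}

The first consequence is that any modulus of continuity suffices in \eqref{eq:mod}. In fact, nearby directions only have to stay away from being orthogonal.

\begin{corollary}\label{cor:CF}
Let $v$ be a suitable weak solution in $Q(1)$. Suppose that for some $\delta,\rho,M>0$ and almost every $t$,
\[
|\xi(x,t)\times\xi(y,t)|\le1-\delta\qquad\mbox{for all }x,y\in\Omega_M(t)\mbox{ with }|x-y|<\rho.
\]
Then every point of $B(1)\times(-1,0]$ is regular. In particular, this holds under \eqref{eq:mod} whenever $\eta(s)\to0$ as $s\to0$.
\end{corollary}

A strong solution of the Cauchy problem with $H^1(\R^3)$ data is suitable up to its maximal time, and has a singular point there if that time is finite. Hence Corollary \ref{cor:CF} answers the question in \cite{BdV}: every positive H\"older exponent gives regularity. Within the class of suitable weak solutions, it also removes the Type I assumption from \cite{GM}.

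Next, let $\mathcal I\subset\mathbb S^2$ be the set of limits of $\xi(x_n,t_n)$ along regular points $(x_n,t_n)\to(0,0)$ in $Q(1)$ with $|\omega(x_n,t_n)|\to\infty$. By \cite[Corollary 1.5]{LRT}, $\mathcal I$ meets every great circle if the origin is singular. We can say more.

\begin{corollary}\label{cor:I}
If the origin is singular, then $\mathcal I$ contains a compact \emph{connected} set which meets every great circle.
\end{corollary}

Our second theorem places no condition on the relative directions of different vortex lines. A \emph{vortex arc} in $\Omega_M(t)$ is a curve $\gamma:[0,L]\to\Omega_M(t)$ with $\gamma'(s)=\xi(\gamma(s),t)$.

\begin{theorem}\label{thm:B}
Let $v$ be a suitable weak solution to the Navier-Stokes equations in $Q(1)$, and let $\delta>0$, $M\ge0$. Suppose that for almost every $t\in(-1,0)$,
\begin{equation}\label{eq:B}
\xi(x,t)\cdot\xi(y,t)\ge\delta\qquad\mbox{whenever $x,y$ lie on a common vortex arc in }\Omega_M(t).
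\end{equation}
Then every point of $B(1)\times(-1,0]$ is regular.
\end{theorem}

Thus, arbitrarily close to a singularity, some vortex line of arbitrarily high vorticity must turn through almost a right angle, or more. This gives a rigorous form to part of the heuristic in \cite{LRT} that stretching alone should not create a singularity. It also shows that, of the three derivatives of $\xi$ bounded in \cite{CF}, only the one along $\xi$ is needed.

\begin{corollary}\label{cor:curv}
Let $v$ be a suitable weak solution in $Q(1)$. Suppose that for some $C,M>0$ and almost every $t$, the curvature of vortex lines satisfies $|\xi\cdot\nabla\xi|\le C$ in $\Omega_M(t)$. Then every point of $B(1)\times(-1,0]$ is regular. The same is true if $\xi$ has a time-independent modulus of continuity along the vortex arcs in $\Omega_M(t)$, with respect to arclength.
\end{corollary}

For the Euler equations, criteria involving the curvature of vortex lines together with bounds on the velocity were obtained in \cite{DHY}.

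\begin{remark}
Two natural questions are not settled here. One is the half space condition $\omega_3\ge0$ raised in \cite{LRT}, which lies at the endpoint $\delta=0$ of \eqref{eq:A}. The other is the common generalization of our two theorems, in which each vortex line lies in its own cone of fixed opening angle less than $\pi$. In that case we prove that any singularity is of Type I (Proposition \ref{prop:typeI}), but we do not exclude it.
\end{remark}

\paragraph{Main ideas of the proof.}
As in \cite{LRT}, we bound a vorticity flux by its value on a shell of regular points, deduce Type I bounds, and study a blow-up limit. The difficulty with a threshold $M>0$ is that vortex lines can turn freely in $\{|\omega|\le M\}$ and then re-enter the high vorticity region. In \cite{LRT} this is handled by an evolution equation for the flux, which needs a fixed axis. We work at a fixed time instead. The flux entering the high vorticity region is controlled by the a priori estimate
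\[
\sup_t\int_{\{|\omega|\le\mu\}}|\nabla\omega|\,dx\le N\mu^{7/8},
\]
which holds locally for \emph{every} suitable weak solution. The reason is that a ball on which the solution is regular at scale $\rho$ contributes $O((\mu\rho^2)^{7/8})$, while only $O(\rho^{-5/3})$ such balls are needed, and $\frac74>\frac53$.

To break the scaling, we replace the De Giorgi-Nash-Moser argument of \cite{LRT} by spatial analyticity. For a moving double cone, the finiteness of the flux forces the vorticity of the blow-up limit to vanish in an open sector at the final time. It then vanishes identically, which implies regularity. This already proves Corollary \ref{cor:CF}.

For the two theorems we must also exclude limits in which differently oriented bundles of vortex lines are separated by a surface of zeros of $\omega$. Shortly before such a surface forms, the vorticity near it is described by Hermite polynomials. We show that this produces hairpin-shaped vortex lines, unless the leading coefficient of $\omega$ is divergence free on the surface. In the latter case that coefficient carries a conserved flux, which is incompatible with its decay at infinity.

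\paragraph{Organization of the paper.}
Section \ref{sec:2} contains notation and standard facts. In Section \ref{sec:3} we bound the vorticity flux, derive the Type I bounds and construct blow-up limits. Section \ref{sec:4} treats moving double cones, and Section \ref{sec:5} studies zero surfaces. The theorems are proved in Section \ref{sec:6} and the corollaries in Section \ref{sec:7}.

\section{Preliminaries}\label{sec:2}

We write $B(r;x_0)$ for the open ball centered at $x_0$, and $Q(r;x_0,t_0)=B(r;x_0)\times(t_0-r^2,t_0)$. The letter $C$ denotes constants that may change from line to line. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$.

\subsection{Suitable weak solutions}

A suitable weak solution in $Q(1)$ is a distributional solution $(v,p)$ of \eqref{eq:NS} with $v\in L^\infty_tL^2_x\cap L^2_tH^1_x(Q(1))$ and $p\in L^{3/2}(Q(1))$, such that
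\[
\int_{B(1)}|v|^2\varphi(x,t)\,dx+2\int_{-1}^t\!\int_{B(1)}|\nabla v|^2\varphi\le\int_{-1}^t\!\int_{B(1)}\Big[|v|^2(\partial_t\varphi+\Delta\varphi)+(|v|^2+2p)\,v\cdot\nabla\varphi\Big]
\]
for almost every $t$ and all smooth $\varphi\ge0$ vanishing near the parabolic boundary. By interpolation, $v\in L^{10/3}(Q(1))$. We use the scale-invariant quantities
\begin{align*}
A(r)&=\frac1r\sup_{-r^2<t<0}\int_{B(r)}|v|^2dx,& E(r)&=\frac1r\int_{Q(r)}|\nabla v|^2dxdt,\\
F(r)&=\frac1{r^2}\int_{Q(r)}|v|^3dxdt,& D(r)&=\frac1{r^2}\int_{Q(r)}|p|^{3/2}dxdt,
\end{align*}
and write $F(r;x_0,t_0)$, etc., for their translates. The local energy inequality and the decomposition of the pressure give the standard estimates (see \cite{Lin,Se})
\begin{align}
A(r)+E(r)&\le C\big(F(2r)^{2/3}+F(2r)+D(2r)\big),\label{eq:energy}\\
D(\vartheta r)&\le C\big(\vartheta D(r)+\vartheta^{-2}F(r)\big),\qquad0<\vartheta\le1.\label{eq:pressure}
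\end{align}

\begin{definition}
The solution is of \emph{Type I} at the origin if $\sup_{0<r<1}(A+E+F+D)(r)<\infty$.
\end{definition}

\subsection{Partial regularity and compactness}\label{sec:22}

\begin{lemma}[\cite{CKN,Lin}, {\cite[Lemma 2.2]{ESS}}]\label{lem:eps}
There are universal constants $\eps_0,C_j>0$ with the following property. If $(F+D)(r;x_0,t_0)\le\eps_0$, then for every $j\ge0$ the function $\nabla^jv$ is continuous in the closure of $Q(r/2;x_0,t_0)$, and $|\nabla^jv|\le C_jr^{-1-j}$ there.
\end{lemma}

At a regular point $F(r)=O(r^3)$, so $D(r)\to0$ by iterating \eqref{eq:pressure}. It follows that the regular set is relatively open in $B(1)\times(-1,0]$. On it, all spatial derivatives of $v$ are continuous, and by \eqref{eq:vort} so are those of $\partial_t\omega$.

The Caffarelli-Kohn-Nirenberg theorem \cite{CKN,Lin} states that the singular set in $B(1)\times(-1,0]$ has zero one-dimensional parabolic Hausdorff measure. We use three consequences.
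\begin{enumerate}[(1)]
\item $\Reg(t)=B(1)$ for almost every $t$.
\item $\Reg(t)$ is connected and dense in $B(1)$ for every $t\in(-1,0]$.
\item There is a \emph{regular shell}: for some $\frac14<a_1<a_2<\frac12$, the compact set $\{a_1\le|x|\le a_2\}\times[-\frac14,0]$ consists of regular points.
\end{enumerate}

\begin{lemma}[see \cite{Lin,RS,AB}]\label{lem:compact}
Let $(v_n,p_n)$ be suitable weak solutions in $Q(R_n)$, with $R_n\to\infty$ and $(F+D)(R)\le C_*$ for all $n$ and all $R<R_n$. Then a subsequence converges, with $v_n\to\hat v$ in $L^3(Q(R))$ and $p_n\rightharpoonup\hat p$ in $L^{3/2}(Q(R))$ for every $R$. The limit is a suitable weak solution in every $Q(R)$, and satisfies $(F+D)(R)\le C_*$.

If $\KK\subset\R^3\times(-\infty,0]$ is a compact set of regular points of $\hat v$, then $\KK$ consists of regular points of $v_n$ for large $n$, and $\nabla^j\omega_n\to\nabla^j\hat\omega$ uniformly on $\KK$ for every $j$.
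\end{lemma}

The second part is the persistence of singularities. Near $\KK$, strong convergence and iteration of \eqref{eq:pressure} make Lemma \ref{lem:eps} applicable to $v_n$ at a scale independent of $n$, and \eqref{eq:vort} gives equicontinuity in time.

\subsection{Spatial analyticity}

The next lemma goes back to Kahane \cite{Ka}; see \cite{CIV} for a recent application to potential singularities. We include a proof because we need the statement at the final time.

\begin{lemma}\label{lem:analytic}
For every $t\in(-1,0]$, $v(\cdot,t)$ is real analytic in $\Reg(t)$.
\end{lemma}

\begin{proof}
After rescaling around a regular point, all spatial derivatives of $v$ are continuous in $\overline{Q(1)}$. Put $d(x,t)=\min(1-|x|,1-\sqrt{-t})$ and
\[
m_j=\frac1{j!}\max_{|\alpha|=j}\sup_{Q(1)}d^{\,j}|\partial^\alpha v|<\infty.
\]
A solution of the Stokes system $\partial_tV-\Delta V+\nabla P=f$, $\nabla\cdot V=0$ in $Q(\rho;z)$ satisfies
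\[
|\nabla V(z)|\le C\big(\rho^{-1}\sup|V|+\rho\sup|f|\big).
\]
Indeed, the heat equation for $\nabla\times V$ gives an interior $C^{1/2}_x$ bound, and one then applies the Schauder estimate to $-\Delta V=\nabla\times(\nabla\times V)$.

Take $V=\partial^\alpha v$ with $|\alpha|=j$, $f=-\partial^\alpha\nabla\cdot(v\otimes v)$ and $\rho=\kappa d(z)/(j+1)$, where $\kappa\le\frac12$. In $Q(\rho;z)$ we have $d^{-j-1}\le2d(z)^{-j-1}$, so the Leibniz rule gives
\[
m_{j+1}\le\frac C\kappa m_j+\frac{C\kappa}{j+1}\sum_{i=0}^{j+1}m_im_{j+1-i}.
\]
Choose $\kappa$ with $C\kappa(1+m_0)\le\frac14$. The terms $i=0$ and $i=j+1$ are absorbed on the left, and induction yields $m_j\le(1+m_0)(4C/\kappa)^j$. By continuity, the resulting bounds on $\partial^\alpha v$ also hold at $t=0$.
\end{proof}

\section{Boundedness of the vorticity flux}\label{sec:3}

Throughout this section, $v$ is a suitable weak solution in $Q(1)$. The first two lemmas need no geometric assumption.

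The following estimate can be compared with Constantin's time-averaged bounds for level sets of the vorticity \cite{Co}. Its proof uses the counting argument behind the bound $\frac53$ for the box dimension of the singular set \cite{RoS}. A decomposition according to regularity scales is also used in \cite{Ya}.

\begin{lemma}\label{lem:leak}
There is a constant $N=N(v,p)$ such that, for all $t\in[-\frac14,0]$ and $\mu>0$,
\begin{equation}\label{eq:leak}
\int_{\{x\in\Reg(t)\cap B(1/2)\,:\,|\omega(x,t)|\le\mu\}}|\nabla\omega(x,t)|\,dx\le N\mu^{7/8}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: one ball.} Let $f$ be a function on an interval of length at most $1$, with $|f'|+|f^{(8)}|\le C$. We claim that
\begin{equation}\label{eq:1D}
\int_{\{|f|\le\lambda\}}|f'|\,ds\le C\lambda^{7/8}\qquad\mbox{for all }\lambda>0.
\end{equation}
This is trivial for $\lambda\ge1$. Otherwise, cut the interval into at most $2\lambda^{-1/8}$ pieces of length at most $\lambda^{1/8}$. On each piece, a Taylor polynomial $P$ of degree $7$ satisfies $|f-P|\le C\lambda$ and $|f'-P'|\le C\lambda^{7/8}$. Since $P$ has at most seven intervals of monotonicity, $\int_{\{|P|\le C\lambda\}}|P'|\le C\lambda$. So each piece contributes at most $C\lambda$, which proves \eqref{eq:1D}.

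Suppose now that $(F+D)(\rho;x_0,t)\le\eps_0$. By Lemma \ref{lem:eps}, we may apply \eqref{eq:1D} to the components of $\rho^2\omega(x_0+\rho\,\cdot,t)$ on segments in $B(1/2)$ parallel to the axes. Fubini's theorem gives
\begin{equation}\label{eq:oneball}
\int_{B(\rho/2;x_0)\cap\{|\omega|\le\mu\}}|\nabla\omega(x,t)|\,dx\le C(\mu\rho^2)^{7/8}.
\end{equation}

\emph{Step 2: counting the balls.} Write $p=p_1+p_2$, where $p_1=R_iR_j(v_iv_j\one_{B(1)})$ and $R_i$ are the Riesz transforms. Then $g=|v|^{10/3}+|p_1|^{5/3}$ is integrable in $Q(1)$, and $p_2\in L^{3/2}(Q(1))$ is harmonic in $x$. For $x\in B(1/2)$ and $\rho\le\frac18$, H\"older's inequality and the mean value property give
\[
(F+D)(\rho;x,t)\le C\Big(\rho^{-5/3}\int_{Q(\rho;x,t)}g\Big)^{9/10}+C\rho\int_{Q(1)}|p_2|^{3/2}.
\]
Fix $\rho_0\le\frac18$ so that the last term is at most $\eps_0/2$ for $\rho\le\rho_0$.

For $x\in\Reg(t)\cap B(1/2)$, let $\rho(x)$ be the largest of the numbers $\rho=2^{-j}\rho_0$, $j\ge0$, for which $(F+D)(\rho;x,t)\le\eps_0$. It exists because $(x,t)$ is regular. If $\rho(x)=\rho<\rho_0$, then maximality implies
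\[
\int_{Q(2\rho;x,t)}g\ge c\rho^{5/3}
\]
with a universal $c>0$. Take a maximal $\frac\rho2$-separated subset $\{x_i\}$ of $\{\rho(x)=\rho\}$. The balls $B(\rho/2;x_i)$ cover this set, and the cylinders $Q(2\rho;x_i,t)$ have bounded overlap. Hence there are at most $C\|g\|_{L^1}\rho^{-5/3}$ points $x_i$. For $\rho=\rho_0$, there are at most $C\rho_0^{-3}$. Summing \eqref{eq:oneball}, we bound the left side of \eqref{eq:leak} by
\[
C\mu^{7/8}\Big(\rho_0^{-5/4}+\|g\|_{L^1}\sum_{j\ge1}(2^{-j}\rho_0)^{\frac74-\frac53}\Big).
\]
The series converges, and the bound does not depend on $t$.
\end{proof}

Take a regular shell with radii $a_1<a_2$, and $\phi\in C_c^\infty(B(a_2))$ with $0\le\phi\le1$ and $\phi=1$ in $B(a_1)$. For $M\ge0$ define
\[
\Phi(t)=\int|\omega(x,t)||\nabla\phi|\,dx+4\|\chi'\|_\infty NM^{7/8},\qquad\Phi_*=\sup_{-1/4\le t\le0}\Phi(t).
\]
The function $\Phi$ is continuous and $\Phi_*<\infty$, because $\nabla\phi$ is supported in the shell.

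The next lemma says that the vortex lines of high vorticity carry a total flux of at most $\Phi(t)$. It is in the spirit of Smirnov's decomposition of vector fields into curves \cite{Sm}, but the proof is direct.

\begin{lemma}\label{lem:flux}
Let $t\in(-\frac14,0)$ with $\Reg(t)=B(1)$. Let $f\ge0$ be a Borel function such that $\int_\gamma f\,ds\le1$ for every vortex arc $\gamma$ in $\Omega_M(t)$. Then
\begin{equation}\label{eq:flux}
\int_{B(a_1)\cap\Omega_{2M}(t)}f\,|\omega(x,t)|\,dx\le\Phi(t).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $M>0$, since the case $M=0$ follows by letting $M\to0$. The time is fixed and omitted. Put $\theta=\phi\,\chi(|\omega|/M)$. By Lemma \ref{lem:leak},
\begin{equation}\label{eq:theta}
\int|\omega\cdot\nabla\theta|\,dx\le\int|\omega||\nabla\phi|\,dx+2\|\chi'\|_\infty\int_{B(1/2)\cap\{|\omega|\le2M\}}|\nabla\omega|\,dx\le\Phi(t).
\end{equation}
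Choose $\phi_1\in C_c^\infty(B(1))$ equal to $1$ in $B(1/2)$, and let $X_s$ be the flow of $\nabla\times(\phi_1v)$. It preserves Lebesgue measure on $B(1)$, and its generator equals $\omega$ on the support of $\theta$.

Fix $x\in B(1)$ and $T>0$, and set $\Theta(s)=\theta(X_s(x))$ for $0\le s\le T$. For $0<\lambda<1$, the set $\{\Theta>\lambda\}$ has at most $1+\#\Theta^{-1}(\lambda)$ components. Each compact subinterval of a component parametrizes a vortex arc in $\Omega_M(t)$. So the integral of $(f|\omega|)(X_s(x))$ over a component is at most $1$. Integrating in $\lambda$ and using $\int\#\Theta^{-1}(\lambda)\,d\lambda=\int_0^T|\Theta'|\,ds$, we get
\[
\int_0^T(\theta f|\omega|)(X_s(x))\,ds\le1+\int_0^T|\omega\cdot\nabla\theta|(X_s(x))\,ds.
\]
Integration over $x\in B(1)$ gives
\[
T\int\theta f|\omega|\,dx\le|B(1)|+T\int|\omega\cdot\nabla\theta|\,dx.
\]
Divide by $T$, let $T\to\infty$, and use \eqref{eq:theta}.
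\end{proof}

\begin{definition}
We say that $v$ has the \emph{$(K,M)$ chord-arc property} at time $t$ if every vortex arc $\gamma:[0,L]\to\Omega_M(t)$ satisfies $L\le K|\gamma(L)-\gamma(0)|$.
\end{definition}

If $\gamma'\cdot e\ge\delta$ for a unit vector $e$, then $\delta L\le(\gamma(L)-\gamma(0))\cdot e$. Hence each of \eqref{eq:A} and \eqref{eq:B} implies the chord-arc property with $K=1/\delta$. We call $t\in(-\frac14,0)$ \emph{admissible} if $\Reg(t)=B(1)$ and the geometric hypothesis under consideration holds at time $t$. Almost every time in this interval is admissible.

\begin{proposition}\label{prop:typeI}
Suppose that $v$ has the $(K,M)$ chord-arc property for almost every $t$.
\begin{enumerate}[(i)]
\item The solution is of Type I at the origin.
\item If $M=0$ and $\omega(\cdot,0)=0$ in $\Reg(0)$, then the origin is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
The part of a vortex arc in $\Omega_M(t)$ lying in a ball of radius $r$ has length at most $2Kr$, as one sees by considering its first and last points in the closed ball. Fix $0<\tau<\frac14$ and apply Lemma \ref{lem:flux} to $f=(2Kr)^{-1}\one_{B(r;y)}$. For admissible $t\in(-\tau,0)$, all $y\in\R^3$ and all $r>0$, we obtain
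\begin{equation}\label{eq:morrey}
\int_{B(r;y)\cap B(a_1)}|\omega(x,t)|\,dx\le\Lambda r,\qquad\Lambda=2K\sup_{-\tau<s<0}\Phi(s)+3M.
\end{equation}
We claim that this Morrey bound implies
\begin{equation}\label{eq:limsup}
\limsup_{r\to0}\,(E+F+D)(r)\le C(\Lambda^2+\Lambda^6)
\end{equation}
with a universal $C$. Implications of this kind are known, see \cite{SZ}; we give a short proof based on Hedberg's argument \cite{He}.

Let $v_1=\nabla\times(-\Delta)^{-1}(\omega\one_{B(a_1)})$. Then $v-v_1$ is harmonic in $B(a_1)$ and is bounded in $L^1(B(a_1))$ uniformly in time. So $|v-v_1|\le H$ in $B(1/8)\times(-\tau,0)$ for some constant $H$. Let $r$ be small, and let $m$ be the Hardy-Littlewood maximal function of $|\omega|\one_{B(2r)}$. For $x\in B(r)$ and $0<\rho\le r$, a dyadic decomposition and \eqref{eq:morrey} give
\[
|v_1(x)|\le C\int_{B(a_1)}\frac{|\omega(y)|}{|x-y|^2}\,dy\le C\rho\,m(x)+\frac{C\Lambda}\rho.
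\]
Optimizing in $\rho$ yields $|v_1|\le C(\Lambda m)^{1/2}+C\Lambda/r$. By the $L^2$ maximal theorem,
\[
\frac1r\int_{Q(r)}|v|^4\le C\big(\Lambda^2E(2r)+\Lambda^4+H^4r^4\big),
\]
and H\"older's inequality gives
\begin{equation}\label{eq:F}
F(r)\le C\big(\Lambda^{3/2}E(2r)^{3/4}+\Lambda^3+H^3r^3\big).
\end{equation}
Put $Y=E+D$. For $\vartheta\le\frac14$, \eqref{eq:energy} and \eqref{eq:pressure} imply
\[
Y(\vartheta r)\le C\vartheta Y(r)+C\vartheta^{-2}\big(F(r/2)+F(r/2)^{2/3}\big).
\]
Fix $\vartheta$ with $C\vartheta\le\frac14$. By \eqref{eq:F} and Young's inequality,
\[
Y(\vartheta r)\le\tfrac12Y(r)+C\big(\Lambda^2+\Lambda^6+H^2r^2+H^3r^3\big).
\]
Iterating this inequality and using \eqref{eq:F} once more, we get \eqref{eq:limsup}. Together with \eqref{eq:energy}, this proves (i).

Under the assumptions of (ii), $\Phi(t)\to0$ as $t\to0$. So $\Lambda$ is as small as we wish when $\tau$ is small, and the origin is regular by \eqref{eq:limsup} and Lemma \ref{lem:eps}.
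\end{proof}

Suppose that $v$ has the $(K,M)$ chord-arc property for almost every $t$, and let $r_n\to0$. By Proposition \ref{prop:typeI} and Lemma \ref{lem:compact}, a subsequence of $v^{(r_n)}$ converges to an ancient solution $\hat v$, which we call a \emph{blow-up limit}. If the origin is regular for $\hat v$, then it is regular for $v$. We write $\hat\omega$, $\hat\xi$, $\hat\Reg(t)$ and $\hat\Omega_0(t)$ for the objects associated with $\hat v$; the last two are subsets of $\R^3$.

\begin{lemma}\label{lem:limit}
A blow-up limit has the following properties.
\begin{enumerate}[(i)]
\item It has the $(K,0)$ chord-arc property at every $t\le0$.
\item If $v$ satisfies the hypothesis of Theorem \ref{thm:A}, then for every $t\le0$ and every component $U$ of $\hat\Omega_0(t)$ there is a unit vector $e$ with $\hat\xi\cdot e\ge\delta$ in $U$.
\item There are $0<b_1<b_2$, $R_n\to\infty$ and constants $C_j'$ such that, for each fixed $t\le0$ and all large $n$, the shell $S_n=\{b_1R_n\le|x|\le b_2R_n\}$ lies in $\hat\Reg(t)$, and
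\begin{equation}\label{eq:decay}
|\nabla^j\hat\omega(\cdot,t)|\le C_j'R_n^{-2-j}\quad\mbox{in }S_n,\qquad j\ge0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t\le0$, and choose $t_n\to t$ such that $r_n^2t_n$ is admissible for $v$. Let $\omega_n$ be the vorticity of $v^{(r_n)}$ at time $t_n$, and let $\KK\subset\hat\Omega_0(t)$ be compact. In a fixed neighborhood of $\KK$ we have $|\omega_n|>Mr_n^2$ for large $n$, and $\omega_n/|\omega_n|\to\hat\xi(\cdot,t)$ in $C^1$.

By continuous dependence for ordinary differential equations, every vortex arc in $\hat\Omega_0(t)$ is therefore a limit of vortex arcs in $\{|\omega_n|>Mr_n^2\}$ of the same length. This proves (i).

If $\KK$ is also connected, it lies in one component of $\{|\omega_n|>Mr_n^2\}$. A limit point $e$ of the corresponding axes satisfies $\hat\xi\cdot e\ge\delta$ on $\KK$. Exhausting $U$ by compact connected sets and taking another limit point proves (ii).

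For (iii), note that $F+D$ is bounded for $\hat v$ at all scales. By Lemma \ref{lem:compact}, $\hat v^{(R_n)}$ converges along some sequence $R_n\to\infty$. Take a regular shell of the limit, with radii $b_1<b_2$. On it, the vorticities of $\hat v^{(R_n)}$ converge uniformly with all spatial derivatives. Since $t/R_n^2\in[-\frac14,0]$ for large $n$, scaling back gives \eqref{eq:decay}.
\end{proof}

\section{Vanishing of the vorticity in a sector}\label{sec:4}

We now show that a flux bound in a single sector, at the final time, is enough for regularity.

\begin{proposition}\label{prop:sector}
Let $v$ be a suitable weak solution in $Q(1)$ with the $(K,M)$ chord-arc property for almost every $t$. Suppose that for some $r>0$ and some nonempty open cone $\Sigma\subset\R^3\setminus\{0\}$ with vertex at the origin,
\begin{equation}\label{eq:sector}
\int_{\Sigma\cap B(r)\cap\Reg(0)}\frac{|\omega(x,0)|}{|x|}\,dx<\infty.
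\end{equation}
Then the origin is regular.
\end{proposition}

\begin{proof}
Let $\hat v$ be a blow-up limit along $r_n\to0$. The integral in \eqref{eq:sector} is scale-invariant. Hence, for every compact $\KK\subset\Sigma\cap\hat\Reg(0)$,
\[
\int_\KK\frac{|\hat\omega(x,0)|}{|x|}\,dx=\lim_{n\to\infty}\int_{r_n\KK}\frac{|\omega(x,0)|}{|x|}\,dx=0.
\]
So $\hat\omega(\cdot,0)$ vanishes in a nonempty open subset of the connected set $\hat\Reg(0)$. By Lemma \ref{lem:analytic}, it vanishes in all of $\hat\Reg(0)$. Lemma \ref{lem:limit}(i) and Proposition \ref{prop:typeI}(ii) show that the origin is regular for $\hat v$, and hence for $v$.
\end{proof}

To verify \eqref{eq:sector}, we use the equatorial sectors
\[
\Sigma(e,\delta)=\Big\{x\in\R^3:|x\cdot e|<\frac\delta2|x|\Big\}.
\]
The weight $1/|x|$ also appears, through an average over planes, in the flux obstruction of \cite{G2} for fields of size $|x|^{-2}$.

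\begin{lemma}\label{lem:curve}
Let $e$ be a unit vector, and let $\gamma$ be a $C^1$ curve of unit speed with $|\gamma'\cdot e|\ge\delta$. Then
\[
\int_\gamma\one_{\Sigma(e,\delta)}\frac{ds}{|x|}\le3.
\]
\end{lemma}

\begin{proof}
The sign of $\gamma'\cdot e$ is constant. If $x,y\in\gamma\cap\Sigma(e,\delta)$ and $\ell$ is the length of $\gamma$ between them, then
\[
\big||x|-|y|\big|\le\ell\le\delta^{-1}|(x-y)\cdot e|\le\tfrac12(|x|+|y|).
\]
In particular $|x|\le3|y|$. So the infimum $m$ of $|x|$ over $\gamma\cap\Sigma(e,\delta)$ is positive, this set lies in $\{m\le|x|\le3m\}$, and its length is at most $3m$.
\end{proof}

\begin{proposition}\label{prop:double}
Let $v$ be a suitable weak solution in $Q(1)$, and let $\delta>0$, $M\ge0$. Suppose that for almost every $t$ there is a unit vector $e(t)$ with $|\xi\cdot e(t)|\ge\delta$ in $\Omega_M(t)$. Then the origin is regular.
\end{proposition}

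\begin{proof}
The $(1/\delta,M)$ chord-arc property holds for almost every $t$. Choose admissible times $t_j\to0$ such that $e(t_j)$ converges to some $e$. For large $j$, we have $|\xi\cdot e|\ge\delta/2$ in $\Omega_M(t_j)$. With $\Sigma=\Sigma(e,\delta/2)$, Lemmas \ref{lem:curve} and \ref{lem:flux} give
\[
\int_{\Sigma\cap B(a_1)}\frac{|\omega(x,t_j)|}{|x|}\,dx\le3\Phi_*+2M\int_{B(1)}\frac{dx}{|x|}.
\]
Fatou's lemma yields \eqref{eq:sector}, and Proposition \ref{prop:sector} applies.
\end{proof}

\section{Zero surfaces of the vorticity}\label{sec:5}

In this section, $v$ denotes a blow-up limit and we drop the hats. We fix a time $t\le0$ such that $\omega(\cdot,t)$ is not identically zero in $\Reg(t)$. By analyticity and connectedness, each of its zeros has finite order.

For $k\ge1$, let $Z_k$ be the set of points $x\in\Reg(t)$ such that $\nabla^k\omega(x,t)\neq0$ and $x$ lies on an analytic surface along which $\omega,\nabla\omega,\dots,\nabla^{k-1}\omega$ vanish. Near such a point, $\omega$ is the $k$-th power of the signed distance to the surface times a nonvanishing analytic field. Thus $Z_k$ is an analytic surface which coincides, near each of its points, with the zero set of $\omega(\cdot,t)$. For $x\in Z_k$ and a unit normal $\nu$ at $x$, define the leading coefficient
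\[
W(x,\nu)=\lim_{s\downarrow0}s^{-k}\omega(x+s\nu,t).
\]
It satisfies $k!\,|W|=|\nabla^k\omega|>0$.

\begin{lemma}\label{lem:Z}
\begin{enumerate}[(i)]
\item $Z_k$ is relatively closed in $\{x\in\Reg(t):\nabla^k\omega(x,t)\neq0\}$.
\item If $\Omega_0(t)$ is disconnected, then $Z_k\neq\emptyset$ for some $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be a zero of order exactly $k$. Then some function $g=\partial^\alpha\omega_i$ with $|\alpha|=k-1$ has $g(x)=0$ and $\nabla g(x)\neq0$. In a small neighborhood of $x$, the set $\{g=0\}$ is a connected analytic surface $\Gamma_x$, and it contains all the zeros of order $k$ in that neighborhood. Suppose that these zeros form a subset of $\Gamma_x$ of positive area. By the identity theorem, all derivatives of $\omega$ of order less than $k$ then vanish on $\Gamma_x$, so $x\in Z_k$.

This applies when $x$ is a limit of points of $Z_k$ and $\nabla^k\omega(x,t)\ne0$, since $\Gamma_x$ then contains an open piece of $Z_k$. Hence (i) holds.

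A relatively closed set of zero $\HH^2$ measure cannot disconnect a domain in $\R^3$. So in case (ii) there is a $k$ for which the zeros of order $k$ have positive $\HH^2$ measure. Countably many surfaces $\Gamma_x$ cover them, and the first paragraph applies to one of these.
\end{proof}

The next lemma is the main step. It uses the vorticity equation and the chord-arc property at times slightly earlier than $t$.

\begin{lemma}\label{lem:hairpin}
For either local choice of the normal, $W$ is tangent to $Z_k$ and its surface divergence vanishes.
\end{lemma}

\begin{proof}
In this proof we translate time so that the fixed time is $0$, and $t\le0$ denotes a variable. We write $y=(y_h,y_3)$, and $V^\perp=(-V_2,V_1)$ for $V\in\R^2$.

\emph{Step 1: Lagrangian coordinates.} Parametrize $Z_k$ near the given point $\sigma(0)$ by $\sigma(y_h)$, so that $(\partial_1\sigma,\partial_2\sigma,\nu)$ is positively oriented. Let $g$ be the first fundamental form. For small $y$ and small $t\le0$, define
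\[
\partial_tX=v(X,t),\qquad X(y,0)=\sigma(y_h)+y_3\nu(y_h),
\]
and put
\[
P=\nabla_yX,\qquad G=\frac{P^TP}{\det P},\qquad b=(\det P)\,P^{-1}\omega(X,t).
\]
All $y$-derivatives of $G$ and $b$ are bounded and Lipschitz in $t$. The Jacobian $\det P$ does not depend on $t$, and \eqref{eq:vort} gives $\partial_tb=(\det P)P^{-1}(\Delta\omega)(X,t)$. Recall the change of variables formula
\[
(\det P)P^{-1}(\nabla\times V)(X)=\nabla_y\times\big(P^TV(X)\big).
\]
Applying it to $V=v$, $V=\omega$ and $V=\nabla\times\omega$, and using $\Delta\omega=-\nabla\times\nabla\times\omega$, we obtain
\begin{equation}\label{eq:b}
\nabla_y\cdot b=0,\qquad\partial_tb=-\nabla_y\times J,\qquad J=G\,\nabla_y\times(Gb).
\end{equation}
At $y_3=t=0$, the matrix $G$ is block diagonal with horizontal block $G_h=g/\sqrt{\det g}$. Since $G_h$ is symmetric with determinant $1$,
\begin{equation}\label{eq:Gh}
G_h(G_hV)^\perp=V^\perp\qquad\mbox{for all }V\in\R^2.
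\end{equation}
At $t=0$, the field $b$ vanishes to order $k$ on $\{y_3=0\}$. Because it is divergence free,
\begin{equation}\label{eq:b0}
b_h(y,0)=y_3^kw(y_h)+O(y_3^{k+1}),\qquad b_3(y,0)=-\frac{y_3^{k+1}}{k+1}\nabla_h\cdot w+O(y_3^{k+2})
\end{equation}
for a smooth field $w$. Hence $W$ is tangent to $Z_k$, and $W=(\det g)^{-1/2}(w_1\partial_1\sigma+w_2\partial_2\sigma)$. In particular $w\neq0$, and it remains to show that $\nabla_h\cdot w(0)=0$.

\emph{Step 2: order of vanishing.} Let $\rho=|y_3|+|t|^{1/2}\le1$. We claim that for all $j$ and $\alpha$,
\begin{equation}\label{eq:order}
|\partial_3^j\partial_h^\alpha b|\le C_{j,\alpha}\,\rho^{(k-j)_+},\qquad|\partial_3^j\partial_h^\alpha b_3|\le C_{j,\alpha}\,\rho^{(k+1-j)_+}.
\end{equation}
Suppose that the first bound holds for all $j,\alpha$ with the exponent $\min(m,(k-j)_+)$. This is true for $m=0$. Since \eqref{eq:b} is of second order, $\partial_t\partial_3^j\partial_h^\alpha b=O(\rho^{\min(m,(k-j-2)_+)})$. Integrating in time from $0$ gains a factor $\rho^2$, and by \eqref{eq:b0} we get the bound with $m+2$ in place of $m$. Induction proves the first estimate in \eqref{eq:order}.

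It follows that $\partial_3^j\partial_h^\alpha J=O(\rho^{(k-1-j)_+})$. The equation $\partial_tb_3=\partial_2J_1-\partial_1J_2$ contains only horizontal derivatives of $J$. Integrating it in time and using \eqref{eq:b0} gives the second estimate.

\emph{Step 3: the boundary layer.} For small $\eps>0$, define
\[
b^\eps(y_h,\zeta,s)=\big(\eps^{-k}b_h,\ \eps^{-k-1}b_3\big)(y_h,\eps\zeta,\eps^2s),\qquad s\le0.
\]
This field is divergence free in $(y_h,\zeta)$. By \eqref{eq:order}, all its $(y_h,\zeta)$-derivatives are locally bounded uniformly in $\eps$, and $\partial_\zeta^{k+2}b^\eps\to0$. In what follows, $O(\eps)$ is meant locally uniformly together with all $(y_h,\zeta)$-derivatives.

We have $G(y_h,\eps\zeta,\eps^2s)=G(y_h,0,0)+O(\eps)$ and $\partial_3=\eps^{-1}\partial_\zeta$. Therefore, using \eqref{eq:Gh},
\[
Gb=\eps^k\big[(G_hb_h^\eps,0)+O(\eps)\big],\qquad J=\eps^{k-1}\big[((\partial_\zeta b_h^\eps)^\perp,0)+O(\eps)\big].
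\]
Substituting in \eqref{eq:b}, we find
\[
\partial_sb_h^\eps=\partial_\zeta^2b_h^\eps+O(\eps),\qquad\partial_sb_3^\eps=-\partial_\zeta\nabla_h\cdot b_h^\eps+O(\eps)=\partial_\zeta^2b_3^\eps+O(\eps).
\]
By the Arzel\`a-Ascoli theorem, $b^\eps$ converges along subsequences, locally uniformly with all $(y_h,\zeta)$-derivatives. Each limit is a polynomial in $\zeta$ that solves the heat equation in $(\zeta,s)$, so it is determined by its value at $s=0$, which is given by \eqref{eq:b0}. Consequently
\begin{equation}\label{eq:hermite}
b^\eps(y_h,\zeta,-1)\longrightarrow\Big(H_k(\zeta)\,w(y_h),\ -\frac{H_{k+1}(\zeta)}{k+1}\,\nabla_h\cdot w(y_h)\Big)\quad\mbox{in }C^1_{\rm loc},
\end{equation}
where $H_k=e^{-\partial_\zeta^2}\zeta^k$ is the $k$-th Hermite polynomial evaluated at $\zeta/2$. These polynomials have only real simple zeros, and $H_{k+1}'=(k+1)H_k$. So $H_k$ has a simple real zero $\zeta_0$, and $H_{k+1}(\zeta_0)\neq0$.

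\emph{Step 4: a hairpin.} Suppose that $\nabla_h\cdot w(0)\neq0$. Let $(y_h(\tau),\zeta(\tau))$ be the integral curve of the limit field in \eqref{eq:hermite} that passes through $(0,\zeta_0)$ at $\tau=0$. Then $\zeta'(0)\neq0$, so $H_k(\zeta(\tau))$ changes sign at $\tau=0$. If $c$ is the integral curve of $w$ with $c(0)=0$, then
\[
y_h(\tau)=c(T(\tau)),\qquad T(\tau)=\int_0^\tau H_k(\zeta(\tau'))\,d\tau'.
\]
The function $T$ has a strict local extremum at $0$. Hence there are small $\tau_-<0<\tau_+$ with $y_h(\tau_-)=y_h(\tau_+)\neq0$.

The integral curves of $b^\eps(\cdot,-1)$ through $(0,\zeta_0)$ are nonconstant for small $\eps$, and converge to this curve uniformly on $[\tau_-,\tau_+]$. By the definitions of $b$ and $b^\eps$, the map $(y_h,\zeta)\mapsto X(y_h,\eps\zeta,-\eps^2)$ sends them to reparametrized vortex arcs in $\Omega_0(-\eps^2)$. These arcs converge uniformly to the nonconstant \emph{closed} curve $\sigma(y_h(\tau))$, $\tau_-\le\tau\le\tau_+$. Their chords tend to zero, while their lengths stay bounded below. This contradicts Lemma \ref{lem:limit}(i).
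\end{proof}

We return to the fixed time $t$. The conservation law of Lemma \ref{lem:hairpin} and the decay \eqref{eq:decay} now exclude zero surfaces along which the vortex lines move in a definite direction.

\begin{proposition}\label{prop:nosurface}
Let $U$ be a component of $\Omega_0(t)$. Let $h$ be a bounded smooth function on $\R^3$ whose support is contained in $\Reg(t)$, and let $\kappa\ge0$ be continuous on $\R^3$. Suppose that
\[
\omega\cdot\nabla h\ge\kappa|\omega|\quad\mbox{in }U.
\]
Then $\kappa=0$ on $Z_k\cap\partial U$ for every $k$.
\end{proposition}

\begin{proof}
Let $\tilde Z$ be the set of pairs $(x,\nu)$, with $x\in Z_k$ and $\nu$ a unit normal, such that $x+s\nu\in U$ for all small $s>0$. This condition is locally constant in $(x,\nu)$. So $\tilde Z$ is a smooth surface without boundary, covering $Z_k\cap\partial U$ at most twice. By Lemma \ref{lem:hairpin}, $W$ is a divergence free tangent field on $\tilde Z$. The hypothesis implies $W\cdot\nabla h\ge\kappa|W|$.

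Take the shells $S_n$ from Lemma \ref{lem:limit}(iii). Choose $\phi_n\in C_c^\infty(B(b_2R_n))$ with $0\le\phi_n\le1$, $\phi_n=1$ in $B(b_1R_n)$ and $|\nabla\phi_n|\le C/R_n$. For $\lambda>0$, put $\psi_\lambda=\chi(|\nabla^k\omega|/\lambda)$. By Lemma \ref{lem:Z}(i), $h\phi_n\psi_\lambda$ has compact support on $\tilde Z$. Thus
\[
\int_{\tilde Z}W\cdot\nabla(h\phi_n\psi_\lambda)\,d\HH^2=0.
\]
The zero set of a nontrivial real analytic function has locally finite $\HH^2$ measure \cite[3.4.8]{Fe}. Moreover,
\[
|W\cdot\nabla\psi_\lambda|\le C|\nabla^{k+1}\omega|\,\one_{\{0<|\nabla^k\omega|\le2\lambda\}}.
\]
Letting $\lambda\to0$, we obtain by dominated convergence
\begin{equation}\label{eq:Wflux}
\int_{\tilde Z}\phi_n\kappa|W|\,d\HH^2\le-\int_{\tilde Z}h\,W\cdot\nabla\phi_n\,d\HH^2\le\frac C{R_n}\int_{Z_k\cap S_n}|\nabla^k\omega|\,d\HH^2.
\end{equation}

It remains to bound the last integral. For a smooth function $g$ on an interval, $g'$ vanishes between any two zeros of $g$. Hence
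\[
\sum_{g(s)=0}|g'(s)|\le\sup|g'|+\int|g''|\,ds.
\]
Now let $g$ be a smooth function on $S_n$, and apply this on the segments of $S_n$ parallel to the $x_i$-axis. Where $\nabla g\ne0$, the projection of $\{g=0\}$ along that axis has Jacobian $|\partial_ig|/|\nabla g|$. Using the area formula and summing over $i$, we get
\[
\int_{\{g=0\}\cap S_n}|\nabla g|\,d\HH^2\le C\Big(R_n^2\sup_{S_n}|\nabla g|+R_n^3\sup_{S_n}|\nabla^2g|\Big).
\]
Take for $g$ the derivatives of order $k-1$ of the components of $\omega$, all of which vanish on $Z_k$. By \eqref{eq:decay}, the right side of \eqref{eq:Wflux} is at most $CR_n^{-1-k}$. Letting $n\to\infty$ shows that $\kappa|W|=0$ on $\tilde Z$. Since $W\neq0$, the proof is complete.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:6}

Both hypotheses are preserved under translation, rescaling and restriction to a smaller cylinder, with a change of $M$. It is therefore enough to prove that the origin is regular.

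\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\hat v$ be a blow-up limit. For almost every $t<0$ we have $\hat\Reg(t)=\R^3$. Fix such a time, and suppose that $\hat\Omega_0(t)$ is disconnected. By Lemma \ref{lem:Z}(ii), some $Z_k$ contains a point, and this point lies on the boundary of a component $U$ of $\hat\Omega_0(t)$. Let $e$ be the axis of $U$ given by Lemma \ref{lem:limit}(ii). The functions
\[
h(x)=\arctan(x\cdot e),\qquad\kappa(x)=\frac\delta{1+(x\cdot e)^2}>0
\]
contradict Proposition \ref{prop:nosurface}.

Hence, for almost every $t$, the set $\hat\Omega_0(t)$ is connected or empty, and a single axis $e(t)$ serves for all of it. By Proposition \ref{prop:double}, the origin is regular for $\hat v$, and therefore for $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that the origin is singular, and put $K=1/\delta$. Integrating \eqref{eq:B} along a vortex arc $\gamma$ in $\Omega_M(t)$ shows that
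\begin{equation}\label{eq:acute}
|\gamma'(s)\cdot(x-y)|\ge\delta|x-y|\qquad\mbox{for all $s$ and all }x,y\in\gamma.
\end{equation}

\emph{Step 1: scales at which most vortex lines pass close to the origin.} For admissible $t$ and $x\in\Omega_M(t)$, let $d_t(x)$ be the infimum of $|y|$ over the points $y$ lying on a common vortex arc with $x$ in $\Omega_M(t)$. This function is upper semicontinuous, is constant along vortex arcs, and satisfies $d_t(x)\le|x|$.

For each large $n$, choose an admissible $t_n$ with $|t_n|<n^{-6n^2-1}$. For $1\le m\le n^2$, put $\rho_m=n^{-3m}$ and
\[
G_m=\{x\in\Omega_M(t_n):|x|<n\rho_m,\ d_{t_n}(x)\ge\rho_m/n\}.
\]
The intervals $[\rho_m/n,n\rho_m)$ are disjoint, so a vortex arc meets at most one of the sets $G_m$. Its length inside that set is at most $2Kn\rho_m$. Lemma \ref{lem:flux} gives
\[
\sum_{m=1}^{n^2}\frac1{n\rho_m}\int_{G_m\cap\Omega_{2M}(t_n)}|\omega(x,t_n)|\,dx\le2K\Phi_*.
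\]
Choose $m$ for which the corresponding term is at most $2K\Phi_*/n^2$, and set
\[
r_n=\rho_m,\qquad\omega_n(x)=r_n^2\,\omega(r_nx,t_n),\qquad\mathcal N_n=r_n^{-1}G_m.
\]
Then $r_n\to0$, $t_n/r_n^2\to0$, and
\begin{equation}\label{eq:Nn}
\int_{\mathcal N_n\cap\{|\omega_n|>2Mr_n^2\}}|\omega_n|\,dx\le\frac{2K\Phi_*}n.
\end{equation}
By construction, each point of $B(n)\cap\{|\omega_n|>Mr_n^2\}$ outside $\mathcal N_n$ is joined to $B(1/n)$ by a vortex arc in $\{|\omega_n|>Mr_n^2\}$.

Let $\hat v$ be a blow-up limit along a subsequence of $r_n$. The origin is singular for $\hat v$. On each compact set $\KK\subset\hat\Omega_0(0)$, the fields $\omega_n$ converge uniformly to $\hat\omega(\cdot,0)$. So \eqref{eq:Nn} implies
\begin{equation}\label{eq:small}
|\mathcal N_n\cap\KK|\to0.
\end{equation}

\emph{Step 2: the limit vorticity is transversal to spheres.} Let $x\in\hat\Omega_0(0)$. By \eqref{eq:small}, there are points $x_n\to x$ outside $\mathcal N_n$. Each $x_n$ is joined by a vortex arc to a point $y_n\in B(1/n)$. Applying \eqref{eq:acute} at $x_n$ and passing to the limit, we obtain
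\begin{equation}\label{eq:radial}
|x\cdot\hat\omega(x,0)|\ge\delta|x||\hat\omega(x,0)|\qquad\mbox{for all }x\in\hat\Reg(0).
\end{equation}

\emph{Step 3: the origin is the only singular point of $\hat v$ at time $0$.} Let $x_0\neq0$ and $e=x_0/|x_0|$. Choose $0<\eps<|x_0|/2$ so small that
\[
\Big|\frac{x-y}{|x-y|}-e\Big|\le\frac\delta2\qquad\mbox{for all }x\in B(\eps;x_0),\ y\in B(\eps).
\]
Put $\Sigma_0=B(\eps;x_0)\cap(x_0+\Sigma(e,\delta/2))$ and
\[
f_n(x)=\frac{\one_{\Sigma_0\setminus\mathcal N_n}(x)}{|x-x_0|}.
\]
Let $n$ be large, and let $\gamma$ be a vortex arc in $\{|\omega_n|>Mr_n^2\}$ that meets $\Sigma_0\setminus\mathcal N_n$. It extends to a vortex arc in the same set that also meets $B(1/n)$. By \eqref{eq:acute}, $|\gamma'\cdot e|\ge\delta/2$ along $\gamma$. Lemma \ref{lem:curve}, centered at $x_0$, gives $\int_\gamma f_n\,ds\le3$.

We may therefore apply Lemma \ref{lem:flux} to $(3r_n)^{-1}f_n(\cdot/r_n)$ at time $t_n$. After rescaling, it reads
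\[
\int_{\{|\omega_n|>2Mr_n^2\}}f_n|\omega_n|\,dx\le3\Phi_*.
\]
Restrict the integral to a compact subset of $\Sigma_0\cap\hat\Omega_0(0)$ and let $n\to\infty$, using \eqref{eq:small}. Exhausting that open set by compact sets, we get
\[
\int_{\Sigma_0\cap\hat\Reg(0)}\frac{|\hat\omega(x,0)|}{|x-x_0|}\,dx\le3\Phi_*.
\]
By Lemma \ref{lem:limit}(i) and Proposition \ref{prop:sector}, applied to $\hat v(x_0+\cdot,\cdot)$, the point $(x_0,0)$ is regular. Hence $\hat\Reg(0)=\R^3\setminus\{0\}$.

\emph{Step 4: conclusion.} By Proposition \ref{prop:typeI}(ii), $\hat\omega(\cdot,0)$ is not identically zero. By \eqref{eq:radial}, the function $x\cdot\hat\omega(x,0)$ has the same zeros in $\R^3\setminus\{0\}$ as $\hat\omega(\cdot,0)$. It has mean zero on every sphere centered at the origin, because $\hat\omega$ is a curl. So it takes both signs, and $\hat\Omega_0(0)$ is disconnected.

By Lemma \ref{lem:Z}(ii), there is a point $x_*\in Z_k\cap\partial U$, for some $k$ and some component $U$ of $\hat\Omega_0(0)$. The sign of $x\cdot\hat\omega$ is constant in $U$. Choose a bounded, smooth, nondecreasing function $\beta$ on $[0,\infty)$ that vanishes near $0$ and has $\beta'(|x_*|)>0$. For the appropriate sign, \eqref{eq:radial} shows that
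\[
h(x)=\pm\beta(|x|),\qquad\kappa(x)=\delta\beta'(|x|)
\]
satisfy the hypotheses of Proposition \ref{prop:nosurface}. Since $\kappa(x_*)>0$, this is a contradiction.
\end{proof}

\section{Proofs of Corollaries \ref{cor:CF}, \ref{cor:I} and \ref{cor:curv}}\label{sec:7}

\begin{proof}[Proof of Corollary \ref{cor:CF}]
We may assume $\delta<1$. Given a point $(x_0,t_0)$, restrict $v$ to $Q(r;x_0,t_0)\subset Q(1)$ with $2r<\rho$. Whenever $\Omega_M(t)\cap B(r;x_0)$ is nonempty, let $e(t)$ be the value of $\xi$ at one of its points. For almost every $t$, we have $|\xi\cdot e(t)|\ge\sqrt{2\delta-\delta^2}$ in this set. After rescaling, Proposition \ref{prop:double} shows that $(x_0,t_0)$ is regular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:I}]
Since the origin is singular, the hypothesis of Theorem \ref{thm:A} fails in $Q(1/n)$ with $M=n$ and $\delta=1/n$. So there are $t_n\in(-n^{-2},0)$ and a component $U_n$ of $\Omega_n(t_n)\cap B(1/n)$ such that no unit vector $e$ satisfies $\xi\cdot e\ge1/n$ throughout $U_n$. The closures of the sets $\xi(U_n,t_n)$ are compact and connected. A subsequence converges in the Hausdorff distance to a compact connected set $\mathcal C\subset\mathcal I$.

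If $\mathcal C$ missed a great circle, it would lie in $\{\zeta\in\mathbb S^2:\zeta\cdot e\ge2c\}$ for some unit vector $e$ and some $c>0$. Then $\xi\cdot e\ge c$ in $U_n$ for large $n$ in the subsequence, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curv}]
Under either assumption there is $\ell>0$ such that, for almost every $t$, any two tangents of a vortex arc in $\Omega_M(t)$ of length at most $\ell$ have inner product at least $\frac12$. An arc of length $\ell$ then has a chord of length at least $\ell/2$. Hence every vortex arc in $\Omega_M(t)$ contained in a ball of radius less than $\ell/4$ is shorter than $\ell$. So \eqref{eq:B} holds with $\delta=\frac12$ in all sufficiently small cylinders, and Theorem \ref{thm:B} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} D. Albritton and T. Barker, On local Type I singularities of the Navier-Stokes equations and Liouville theorems, \emph{J. Math. Fluid Mech.} 21 (2019), Paper No. 43.

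\bibitem{BP} T. Barker and C. Prange, Scale-invariant estimates and vorticity alignment for Navier-Stokes in the half-space with no-slip boundary conditions, \emph{Arch. Ration. Mech. Anal.} 235 (2020), 881--926.

\bibitem{BdV} H. Beir\~ao da Veiga, Open problems concerning the H\"older continuity of the direction of vorticity for the Navier-Stokes equations, arXiv:1604.08083.

\bibitem{BB} H. Beir\~ao da Veiga and L. C. Berselli, On the regularizing effect of the vorticity direction in incompressible viscous flows, \emph{Differential Integral Equations} 15 (2002), 345--356.

\bibitem{Be} L. C. Berselli, Some geometric constraints and the problem of global regularity for the Navier-Stokes equations, \emph{Nonlinearity} 22 (2009), 2561--2581.

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, \emph{Comm. Pure Appl. Math.} 35 (1982), 771--831.

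\bibitem{Co} P. Constantin, Navier-Stokes equations and area of interfaces, \emph{Comm. Math. Phys.} 129 (1990), 241--266.

\bibitem{CF} P. Constantin and C. Fefferman, Direction of vorticity and the problem of global regularity for the Navier-Stokes equations, \emph{Indiana Univ. Math. J.} 42 (1993), 775--789.

\bibitem{CIV} P. Constantin, M. Ignatova and V. Vicol, Regularity of asymptotically axisymmetric solutions to the 3D Navier-Stokes equations with analytic forcing, arXiv:2609.20803.

\bibitem{DHY} J. Deng, T. Y. Hou and X. Yu, Geometric properties and nonblowup of 3D incompressible Euler flow, \emph{Comm. Partial Differential Equations} 30 (2005), 225--243.

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v{S}ver\'ak, $L_{3,\infty}$-solutions of Navier-Stokes equations and backward uniqueness, \emph{Russian Math. Surveys} 58 (2003), 211--250.

\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

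\bibitem{GM} Y. Giga and H. Miura, On vorticity directions near singularities for the Navier-Stokes flows with infinite energy, \emph{Comm. Math. Phys.} 303 (2011), 289--300.

\bibitem{G1} Z. Gruji\'c, Logarithmic depletion of vortex stretching and singularity evasion in the 3D Navier-Stokes equations, arXiv:2607.08866.

\bibitem{G2} Z. Gruji\'c, On decay of the local mean oscillations of the vorticity direction in critical Navier-Stokes flows, arXiv:2609.05720.

\bibitem{He} L. I. Hedberg, On certain convolution inequalities, \emph{Proc. Amer. Math. Soc.} 36 (1972), 505--510.

\bibitem{Ka} C. Kahane, On the spatial analyticity of solutions of the Navier-Stokes equations, \emph{Arch. Rational Mech. Anal.} 35 (1969), 386--405.

\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin and V. \v{S}ver\'ak, Liouville theorems for the Navier-Stokes equations and applications, \emph{Acta Math.} 203 (2009), 83--105.

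\bibitem{LRT} Z. Lei, X. Ren and G. Tian, A geometric characterization of potential Navier-Stokes singularities, arXiv:2501.08976.

\bibitem{Lin} F. Lin, A new proof of the Caffarelli-Kohn-Nirenberg theorem, \emph{Comm. Pure Appl. Math.} 51 (1998), 241--257.

\bibitem{Mi} E. Miller, A locally anisotropic regularity criterion for the Navier-Stokes equation in terms of vorticity, \emph{Proc. Amer. Math. Soc. Ser. B} 8 (2021), 60--74.

\bibitem{OAI} OpenAI, Finite time blowup for Navier-Stokes, preprint, September 2026.

\bibitem{RoS} J. C. Robinson and W. Sadowski, Almost-everywhere uniqueness of Lagrangian trajectories for suitable weak solutions of the three-dimensional Navier-Stokes equations, \emph{Nonlinearity} 22 (2009), 2093--2099.

\bibitem{RS} W. Rusin and V. \v{S}ver\'ak, Minimal initial data for potential Navier-Stokes singularities, \emph{J. Funct. Anal.} 260 (2011), 879--891.

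\bibitem{Se} G. Seregin, \emph{Lecture Notes on Regularity Theory for the Navier-Stokes Equations}, World Scientific, 2015.

\bibitem{SZ} G. Seregin and D. Zhou, Regularity of solutions to the Navier-Stokes equations in $\dot B^{-1}_{\infty,\infty}$, \emph{J. Math. Sci.} 244 (2020), 1003--1009.

\bibitem{Sm} S. K. Smirnov, Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows, \emph{St. Petersburg Math. J.} 5 (1994), 841--867.

\bibitem{Ya} J. Yang, Vorticity interior trace estimates and higher derivative estimates via blow-up method, arXiv:2308.09350.

\end{thebibliography}

\end{document}
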